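\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[3D quintic NLS]{Rigidity above the ground state \\ for the 3$d$ energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3$d$ focusing energy-critical nonlinear Schr\"odinger equation beyond the ground state threshold, with no symmetry or finite-mass assumption. We prove that the ground state $W$ is, modulo symmetries, the only nonzero almost periodic solution whose potential energy exceeds that of $W$ by at most a small absolute constant. Consequently, any solution of this size either scatters or converges weakly to $W$, modulo symmetries, along a sequence of times. This includes finite-time blowup, and the energy may be arbitrarily large. The main tool is a virial theorem for non-radial almost periodic solutions of any size.
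\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing energy-critical nonlinear Schr\"odinger equation in three space dimensions,
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=-|u|^4u,\qquad u|_{t=0}=u_0\in\dot H^1(\R^3).
\end{equation}
Its flow conserves the energy $E(u)=\frac12\|\nabla u\|_2^2-\frac16\|u\|_6^6$. The energy is also invariant under the group $G$ of transformations
\[
f(x)\mapsto e^{i\theta}\lambda^{-\frac12}f\bigl(\tfrac{x-x_0}{\lambda}\bigr).
\]
The \emph{ground state} is the stationary solution $W(x)=(1+\frac13|x|^2)^{-1/2}$, and we write $\W=GW$. It satisfies $\|\nabla W\|_2^2=\|W\|_6^6=3E(W)$ and optimizes the Sobolev inequality \cite{Au,Ta}
\begin{equation}\label{sob}
\|W\|_6^4\,\|f\|_6^2\le\|\nabla f\|_2^2 .
\end{equation}
Note that $W\notin L^2$.

Solutions that are smaller than $W$ are now completely understood.

\begin{theorem}[Dynamics up to the threshold, \cite{SZ,CW}]\label{T:known}
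Suppose $E(u_0)\le E(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$. Then the solution to \eqref{nls} is global and scatters in at least one time direction. It scatters in both unless it equals the heteroclinic orbit $W^-$ of \cite{DM} modulo symmetries.
\end{theorem}

For radial data this is due to Kenig and Merle \cite{KM} when $E(u_0)<E(W)$, and to Duyckaerts and Merle \cite{DM} when $E(u_0)=E(W)$. Without symmetry, scattering below the threshold was proved by Killip and Vi\c{s}an \cite{KV} in dimensions $d\ge5$, by Dodson \cite{Do} for $d=4$, and by Su and Zhao \cite{SZ} for $d=3$. The threshold itself was treated by Ma, Miao, Murphy and Zheng \cite{MMMZ} for $d=4$, in \cite{SZ0,MMMZ} for $d\ge5$, and by Chen and Wang \cite{CW} for $d=3$. For $\|\nabla u_0\|_2>\|\nabla W\|_2$, see \cite{MMYZZ}.

New behavior appears immediately above the threshold. Ortoleva and Perelman \cite{OP} constructed global solutions that stay arbitrarily close to $\W$ while their scale tends to zero or infinity. Schmid \cite{Sch} and Kim \cite{Kim2} constructed solutions that concentrate a copy of $W$ in finite time. Nakanishi and Roy \cite{NR} described radial solutions with energy slightly above $E(W)$ once they leave a neighborhood of $\W$. These results leave open what a general solution that stays near $\W$ can do. For instance, they do not exclude time-periodic solutions arbitrarily close to $W$.

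The objects to be classified are the \emph{almost periodic} solutions. These are the maximal-lifespan solutions whose orbit lies in $G\K$ for some compact set $\K\subset\dot H^1$. Duyckaerts, Kenig and Merle \cite{DKM2} showed that every bounded non-scattering solution has such a solution as a weak limit. They pointed out that for \eqref{nls} no rigidity theorem was available, and that in the non-radial case even the motion of the spatial center was uncontrolled. Our main result is a rigidity theorem that holds beyond the threshold.

\begin{theorem}[Rigidity above the ground state]\label{T:rigid}
There is an absolute constant $\eta>0$ with the following property. If $u$ is a nonzero almost periodic solution to \eqref{nls} with
\[
\sup_t\|u(t)\|_6^6\le\|W\|_6^6+\eta,
\]
then $u$ is a stationary element of $\W$.
\end{theorem}

It follows that $W$ is the only obstruction to scattering in this range.

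\begin{theorem}[Universality of the bubble]\label{T:bubble}
Let $u$ be a solution to \eqref{nls} with maximal forward lifespan $[0,T_+)$, and suppose
\begin{equation}\label{hyp}
\limsup_{t\to T_+}\|u(t)\|_6^6<\|W\|_6^6+\eta .
\end{equation}
Then either $T_+=\infty$ and $u$ scatters forward in time, or there exist $t_n\to T_+$, $\theta_n\in\R$, $x_n\in\R^3$ and $\lambda_n>0$, with $\lambda_n^2=o(\min\{t_n,T_+-t_n\})$, such that
\[
e^{-i\theta_n}\lambda_n^{\frac12}u(t_n+\lambda_n^2t,\,x_n+\lambda_n\,\cdot\,)\rightharpoonup W\quad\text{weakly in }\dot H^1,\quad\text{for every }t\in\R .
\]
\end{theorem}

By \eqref{sob}, the hypothesis \eqref{hyp} holds whenever the kinetic energy of $u$ exceeds that of $W$ by a sufficiently small amount. Thus Theorem~\ref{T:bubble} covers all small type II blowup solutions, the class studied for the wave equation in \cite{DKM1}. It also allows radiation of arbitrarily large energy. If $u_0\in L^2$, then $\lambda_n\to0$ because $W\notin L^2$. Hence a finite-mass solution that obeys \eqref{hyp} and stays bounded in $L^\infty$ must scatter.

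Some restriction on size is necessary, as there are other stationary solutions \cite{Di}. The examples of \cite{OP} show that the parameters need not converge. We do not prove the full soliton resolution conjecture in this range: the convergence in Theorem~\ref{T:bubble} is weak, and holds along a sequence of times. The constant $\eta$ is not explicit.

\subsection{Outline of the proof}

Define the stress tensor and its integral by
\[
\Theta_{ab}(f)=\Re(\partial_a\bar f\,\partial_bf)-\tfrac13\delta_{ab}|f|^6,\qquad \T(f)=\int\Theta(f)\,dx .
\]
The trace $K(f)=\tr\T(f)=\|\nabla f\|_2^2-\|f\|_6^6$ is the virial functional. Earlier non-radial arguments use \eqref{sob} to obtain positivity at each fixed time, and this fails above the threshold. We work with time averages instead.

In Sections~\ref{S:stress} and~\ref{S:virial} we prove that $K$ cannot be positive on average along almost periodic solutions, after a Galilean normalization (Theorem~\ref{T:virial}). No size restriction is needed. In three dimensions the Hessian of an interaction Morawetz weight is far from isotropic, so positivity of $\tr\T$ alone is not enough. We show that the extreme long-time averages of $\T$ have rank at most one. The reason is that the time-integrated stress is almost divergence free, while its projection to a plane lives on a set of small area. This step adapts the idea behind Allard's constancy lemma \cite{Al} and the theorem of De Philippis and Rindler \cite{DR}. A positive trace then forces all averages of $\T$ to be positive semidefinite.

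To exploit this we need weights that grow faster than linearly, and these cost a small power of the length of the time interval. We pay for the loss with a one-particle Morawetz estimate. It shows that the solution cannot linger in any ball, which improves the low-frequency bounds by a power. The interaction Morawetz estimate then follows the scheme of \cite{CKSTT,SZ}. From Su and Zhao \cite{SZ} we take the $L^4_x$ bound, the treatment of the exterior potential energy, and the idea that a radius chosen from the mass density contributes with a favorable sign.

In Section~\ref{S:modulation} we prove that $K$ \emph{is} positive on average near $\W$. If $E(u)=E(W)+\delta^2$, then $K$ equals $2\delta^2$ up to a time derivative, localized quadratic terms, and a multiple of the speed of phase rotation. The localized terms average to $o(\delta^2)$ by the RAGE theorem. The phase speed averages to $o(\delta^2)$ because the infinite mass in the tail of $W$ resists rotation. Passing from a linear to a nonlinear Liouville theorem is an idea of Martel and Merle \cite{MM}, and we handle the unstable mode as in \cite{NR}.

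Section~\ref{S:main} combines these results. Theorem~\ref{T:known} is used only in the last step of the proof of Theorem~\ref{T:rigid}. A spectral lemma is proved in Appendix~\ref{S:app}.

\section{Notation and useful lemmas}

\subsection{Notation}
We write $F(u)=|u|^4u$, $S_I(u)=\iint_{I\times\R^3}|u|^{10}$, $\langle f,g\rangle=\Re\int f\bar g$, and $A:B=\tr(AB)$. For dyadic $N$, the smooth projection $P_{\le N}$ has symbol equal to one for $|\xi|\le N$ and zero for $|\xi|\ge2N$. We abbreviate $f_{\le N}=P_{\le N}f$ and $f_N=f_{\le N}-f_{\le N/2}$. By stationary phase, the kernel $\Phi_N$ of $e^{is\Delta}P_{\le N}$ obeys
\begin{equation}\label{kernel}
|\Phi_N(s,x)|\lesssim\kappa_N(s)\Bigl(1+\frac{|x|}{N^{-1}+N|s|}\Bigr)^{-10},\qquad\kappa_N(s):=\min\{N^3,|s|^{-\frac32}\},
\end{equation}
and $\int\kappa_N\,ds\sim N$. We will use the refined Sobolev inequality \cite{GMO}
\begin{equation}\label{refined}
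\|f\|_4^4\lesssim\|\nabla f\|_2^2\,\sup_N N^{-2}\|f_{\le N}\|_\infty^2 .
\end{equation}

\subsection{Local theory}
We use the standard well-posedness, small-data and stability theory for \eqref{nls}; see \cite{KM,KVnotes}. In particular, $S_{[0,T_+)}(u)<\infty$ if and only if $T_+=\infty$ and $u$ scatters. Bounds on $S_I(u)$ and on the $\dot H^1$ norm control all Strichartz norms of $\nabla u$ on $I$.

\begin{lemma}[Profile decomposition, \cite{Ke,KM,KVnotes}]\label{L:profile}
Let $u_n$ be solutions with $u_n(0)$ bounded in $\dot H^1$. Along a subsequence,
\[
u_n(0)=\sum_{j\le J}g_n^je^{is_n^j\Delta}\phi^j+w_n^J .
\]
Here $g_n^j\in G$ has scale $\lambda_n^j$, either $s_n^j\equiv0$ or $s_n^j\to\pm\infty$, and $e^{-is_n^j\Delta}(g_n^j)^{-1}u_n(0)\rightharpoonup\phi^j$. The quantities $\|\nabla\cdot\|_2^2$ and $\|\cdot\|_6^6$ decouple asymptotically.

Let $U^j$ be the solution with $\|U^j(s_n^j)-e^{is_n^j\Delta}\phi^j\|_{\dot H^1}\to0$. Given $I_n=[0,\tau_n]$, let $I_n^j=s_n^j+(\lambda_n^j)^{-2}I_n$. If $\limsup_nS_{I_n^j}(U^j)<\infty$ for every $j$, then
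\[
\limsup_nS_{I_n}(u_n)\le\sum_j\limsup_nS_{I_n^j}(U^j).
\]
\end{lemma}

\subsection{Almost periodicity}

\begin{definition}
A \emph{compact family} is a flow-invariant set $\X=G\K$, where $\K\subset\dot H^1\setminus\{0\}$ is compact and nonempty. It is \emph{at rest} if every $f\in\X\cap L^2$ has zero momentum $P(f)=\int\Im(\bar f\nabla f)$.
\end{definition}

Compact families are closed. If $u\neq0$ is almost periodic, the closure of $\{gu(t)\}$ over all $g\in G$ and all $t$ is a compact family, which we call the \emph{hull} of $u$.

For a solution in $\X$, define the scale $\lambda(t)$ by $\|e^{\lambda(t)^2\Delta}\nabla u(t)\|_2=\frac12\|\nabla u(t)\|_2$. It is continuous in $t$. After modifying $\K$, we can choose $x(t)$ so that
\[
\lambda(t)^{\frac12}u(t,x(t)+\lambda(t)\,\cdot\,)\in\K .
\]
The next lemma is standard (cf.\ \cite{KV}).

\begin{lemma}\label{L:ap}
Let $\X$ be a compact family.
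\begin{itemize}
\item[(i)] All solutions in $\X$ are global.
\item[(ii)] If $|t'-t|\le L\lambda(t)^2$, then $\lambda(t')\sim_L\lambda(t)$ and $|x(t')-x(t)|\lesssim_L\lambda(t)$.
\item[(iii)] Some solution in $\X$ has $\lambda(t)\le1$ for all $t\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
If $T_+<\infty$, then $\lambda(t)\to0$, and so $u(t)\to0$ in $L^2_{\rm loc}$ as $t\to T_+$. For a cutoff $\chi_R$ at radius $R$ we have $|\frac{d}{dt}\|\chi_Ru\|_2|\lesssim R^{-1}$. Thus $\|\chi_Ru(0)\|_2\lesssim T_+/R$ for all $R$, which is absurd. This proves (i). Part (ii) holds because the flow maps $[-L,L]\times\K$ to a compact set.

For (iii), we claim that for each $n$ there is $t_n$ with $\lambda(t)\le2\lambda(t_n)$ whenever $|t-t_n|\le n\lambda(t_n)^2$. Otherwise we find times $\tau_j$ with $\lambda(\tau_{j+1})>2\lambda(\tau_j)$ and $|\tau_{j+1}-\tau_j|\le n\lambda(\tau_j)^2$. Then $|\tau_j-\tau_0|\le n\lambda(\tau_j)^2$, contradicting (ii). Now normalize $u$ at $t_n$, pass to a limit, and rescale.
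\end{proof}

Let $M_R(f)$ and $P_R(f)$ denote the integrals of $|f|^2$ and $\Im(\bar f\nabla f)$ over $\{|x|<R\}$.

\begin{lemma}[Galilean normalization]\label{L:gal}
Let $\X$ be a compact family.
\begin{itemize}
\item[(i)] If $\X$ is at rest, then $|P_R|^2/M_R\to0$ as $R\to\infty$, uniformly on compact subsets of $\X$.
\item[(ii)] $\X$ contains a compact family $\X'$ of constant energy with the following property. Either $\X'$ is at rest, or $\X'\subset L^2$ and the functions $e^{-i\xi(f)\cdot x}f$, with $f\in\X'$ and $\xi(f)=P(f)/\|f\|_2^2$, form a compact family at rest of constant energy.
\end{itemize}
\end{lemma}

\begin{proof}
The quantity
\[
\inf_{\xi\in\R^3}\int_{|x|<R}|(\nabla-i\xi)f|^2=\int_{|x|<R}|\nabla f|^2-\frac{|P_R(f)|^2}{M_R(f)}
\]
increases with $R$. On a compact subset of $\X$ it is continuous in $f$ once $R$ is large. Its limit is $\|\nabla f\|_2^2-\varkappa(f)$, where $\varkappa(f)=|P(f)|^2/\|f\|_2^2$ if $f\in L^2$ and $\varkappa(f)=0$ otherwise. In the second case we use that $M_R\to\infty$ and $|P_R|\le|P_{R'}|+M_R^{1/2}\|\nabla f\|_{L^2(|x|>R')}$. Dini's theorem gives (i). We also see that $\varkappa$ is upper semicontinuous.

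By Zorn's lemma, $\X$ contains a minimal compact family $\X'$. Both $E$ and $\varkappa$ are invariant under $G$ and under the flow. The set where either attains its maximum is therefore a compact family, so both are constant on $\X'$. If $\varkappa=0$ we are done.

Otherwise $\X'\subset L^2$. Let $f_n\to f$ in $\X'$. The vectors $\xi(f_n)$ are bounded; let $\xi'$ be a limit point. Along a subsequence $e^{-i\xi(f_n)\cdot x}f_n\rightharpoonup e^{-i\xi'\cdot x}f$. The squared $\dot H^1$ norms converge to $\|\nabla f\|_2^2-\varkappa\le\|(\nabla-i\xi')f\|_2^2$. Hence the convergence is strong and $\xi'=\xi(f)$. The boost is thus continuous on $\X'$, and Galilean invariance gives (ii).
\end{proof}

\subsection{Removing the low frequencies}\label{S:trunc}
Given a solution $u$, an interval $I$ with left endpoint $t_0$, and a dyadic number $k$, set
\[
l(t)=e^{i(t-t_0)\Delta}P_{\le k}u(t_0),\qquad h=u-l,\qquad\rho=|h|^2,\qquad j=\Im(\bar h\nabla h).
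\]
Then $h\in C_tH^1_x$ and $(i\partial_t+\Delta)h=-F(u)$. In the sense of distributions,
\begin{equation}\label{laws}
\partial_t\rho+2\Div j=\mathfrak m,\qquad\partial_tj+2\Div\Theta(h)-\tfrac12\nabla\Delta\rho=\nabla\mathfrak p+\mathfrak f,
\end{equation}
where
\begin{gather*}
\mathfrak m=-2\Im(\bar hF(u)),\qquad\mathfrak f=2\Re\bigl[(F(u)-F(l))\nabla\bar l\,\bigr],\\
\mathfrak p=\Re\bigl[\bar h(F(u)-F(h))\bigr]-\tfrac13\bigl(|u|^6-|h|^6-|l|^6\bigr).
\end{gather*}
These terms obey
\begin{equation}\label{errors}
|\mathfrak m|+|\mathfrak p|\lesssim(|h|^5+|h||l|^4)|l|,\qquad|\mathfrak f|\lesssim(|h|^5+|h||l|^4)|\nabla l| .
\end{equation}

\section{The averaged stress tensor}\label{S:stress}

We say that a compact family has \emph{positive virial} if there are $c,C>0$ such that
\begin{equation}\label{H}
\int_IK(u(t))\,dt\ge c|I|-C\sup_I\lambda^2
\end{equation}
for every solution $u$ in the family and every compact interval $I$. This section and the next prove the following theorem. In both sections, constants may depend on $\X$.

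\begin{theorem}[Virial theorem]\label{T:virial}
A compact family at rest cannot have positive virial.
\end{theorem}

We begin by upgrading \eqref{H} to a matrix inequality.

\begin{proposition}\label{P:psd}
Suppose that $\X$ has positive virial, and let $\gamma\ge1$. There are $c',C'>0$ such that
\[
\int_IA:\T(u(t))\,dt\ge c'|I|-C'\sup_I\lambda^2
\]
for all solutions $u$ in $\X$, all compact intervals $I$, and all symmetric matrices $A$ with $\gamma^{-1}\Id\le A\le\gamma\,\Id$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the set of all limits of $|I_n|^{-1}\int_{I_n}\T(u_n)\,dt$, where $u_n$ are solutions in $\X$ whose scales satisfy $\sup_{I_n}\lambda^2=o(|I_n|)$. This set is compact, and the trace is at least $c$ on it. It suffices to show that every element of $\mathcal C$ is positive semidefinite. This follows if every extreme point $\bar\T$ of its convex hull has rank at most one.

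Suppose not. Choose coordinates in which $\bar\T$ is diagonal and its upper left $2\times2$ block $\bar\T'$ is invertible. Since $\bar\T\in\mathcal C$, we may fix sequences $u_n,I_n$ that produce it. Let $\eps>0$. The implicit constants below do not depend on $\eps$.

\emph{Step 1: blocks.} Given $L_0$, call $J$ a \emph{block} if $|J|=L_0\lambda_J^2$, where $\lambda_J=\sup_J\lambda$. Working from left to right, we partition $I_n$ into finitely many blocks and a remainder of length $o(|I_n|)$. If $L_0$ is large, the average of $\T(u_n)$ over each block is as close to $\mathcal C$ as we like. The only probability measure on $\mathcal C$ with barycenter $\bar\T$ is the point mass. We can therefore fix $L_0$ so that for large $n$,
\begin{equation}\label{blocks}
\sum_J\Bigl|\int_J\T(u_n)\,dt-|J|\bar\T\Bigr|\le\eps|I_n| .
\end{equation}

\emph{Step 2: an integrable stress tensor.} Let $\Pi(f,g)=\sum_N\overline{f_{\le N/8}}\,g_N$. This paraproduct is bounded from $L^q\times L^{q'}$ to $L^1$ for $1<q<\infty$ \cite{CM}, and it has integral zero. Put
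\[
\mathcal P(f)=|\nabla f|^2+\Re\Bigl[\sum_N\overline{f_{>N/8}}\,\Delta f_N+\Pi(\Delta f,f)+\Pi(F(f),f)-\Pi(f,F(f))\Bigr].
\]
Schur's test bounds the first two terms in brackets in $L^1$ by $\|\nabla f\|_2^2$. So $\mathcal P:\dot H^1\to L^1$ is Lipschitz on bounded sets, and $\int\mathcal P(f)=0$.

The tensor $\widetilde\Theta=\Theta-\frac12\mathcal P\,\Id$ thus has integral $\T$. It commutes with translations and dyadic dilations. By compactness and Lemma~\ref{L:ap}(ii), there are $R_1\ge1$ and points $x_J$ such that
\begin{equation}\label{tight}
\int_{|x-x_J|>R_1\lambda_J}|\widetilde\Theta(u_n(t))|\,dx\le\eps\qquad\text{for }t\in J .
\end{equation}
Write $x=(x',x_3)$, and let $\Omega\subset\R^2$ be the union of the discs with centers $x_J'$ and radii $\eps^{-1}R_1\lambda_J$. Its area is at most $\pi\eps^{-2}R_1^2L_0^{-1}|I_n|$. We rescale $u_n$ so that $|I_n|=\tau$, where $\tau$ is independent of $n$ and so small that $|\Omega|\le\frac12$. Now $\sup_{I_n}\lambda\to0$.

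\emph{Step 3: the conservation law.} Apply Section~\ref{S:trunc} to $u_n$ on $I_n$ with $k=1$. The sets $\K\subset\dot H^1$ and $F(\K)\subset\dot H^{-1}$ are compact. Hence $\|\nabla l\|_2$, $\|\nabla l\|_\infty$, $\|P_{>1}u_n\|_2$ and $\|P_{\le1}F(u_n)\|_2$ tend to zero uniformly on $I_n$. By Duhamel's formula so does $\|h\|_2$, and then so does $\|h\|_3$. By \eqref{errors}, $j$, $\mathfrak p$ and $\mathfrak f$ are $o(1)$ in $L^\infty_tL^1_x$.

The equation for $h$ gives
\[
\partial_t\Im\Pi(h,h)=\Re\bigl[\Pi(h,\Delta h+F(u_n))-\Pi(\Delta h+F(u_n),h)\bigr].
\]
Since $\frac12\Delta\rho=|\nabla h|^2+\Re(\bar h\Delta h)$, it follows that
\[
\tfrac12\Delta\rho=\partial_t\Im\Pi(h,h)+\mathcal P(h)+o_{L^1}(1),\qquad\text{with}\quad\|\Pi(h,h)\|_1=o(1).
\]
Insert this into \eqref{laws} and integrate in $t$ and $x_3$. The upper left block $\Sigma(x')$ of $\iint\widetilde\Theta(u_n)\,dx_3\,dt$ then satisfies
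\[
\Div\bigl(\Sigma+o_{L^1}(1)\bigr)=o_{L^1}(1)\qquad\text{on }\R^2 .
\]

Let $\mu=\sum_J|J|\delta_{x_J'}$. By \eqref{blocks} and \eqref{tight}, $\Sigma$ equals $\bar\T'\mu+\sum_J\Sigma_J$ up to a measure of total variation $O(\eps\tau)$. Here $\Sigma_J$ is a measure of mean zero and total variation $O(|J|)$, supported in $\{|x'-x'_J|\le R_1\lambda_J\}$. Thus for large $n$,
\begin{equation}\label{gradmu}
\bar\T'\nabla\mu=-\Div\Bigl(\sum_J\Sigma_J+\nu\Bigr)+\nu',\qquad\|\nu\|_{1}+\|\nu'\|_{1}\lesssim\eps\tau .
\end{equation}
After mollifying at a scale below $\min_J\lambda_J$, we may assume that all terms are smooth.

\emph{Step 4: a weak-type estimate.} Fix a radial $0\le\varphi\in C_c^\infty(\R^2)$ of integral one that is positive on $\{|x'|\le2\}$. By Newton's theorem, $\Gamma=\nabla\Delta^{-1}(\delta_0-\varphi)$ has compact support. We have $\mu-\varphi*\mu=\sum_a\Gamma_a*\partial_a\mu$, and $\mu$ vanishes off $\Omega$. Since $\bar\T'$ is invertible, \eqref{gradmu} gives
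\[
\varphi*\mu\lesssim|\nabla\Gamma*\nu|+g\quad\text{on }\Omega^c,\qquad g:=|\Gamma*\nu'|+\sum_J|\nabla\Gamma*\Sigma_J| .
\]
As $\Sigma_J$ has mean zero and $|\nabla^2\Gamma|\lesssim|x'|^{-3}$, we have $\|g\|_{L^1(\Omega^c)}\lesssim\eps\tau$.

Let $Q$ be a unit square. Then $\varphi*\mu\gtrsim\mu(Q)$ on $Q$, and $|Q\setminus\Omega|\ge\frac12$. Convolution with $\nabla\Gamma$ is of weak type $(1,1)$. Therefore
\[
\mu(Q)\lesssim\int_{Q\setminus\Omega}g+\int_{CQ}|\nu| .
\]
Summing over a tiling of the plane gives $\tau-o(1)\lesssim\eps\tau$. This is false for small $\eps$.
\end{proof}

\section{Proof of the virial theorem}\label{S:virial}

Suppose towards a contradiction that $\X$ is at rest and has positive virial. Fix a solution $u$ in $\X$ with $\lambda\le1$. Compactness and dispersion give $\|e^{-it\Delta}u(t)\|_6\to0$ as $t\to\pm\infty$. Hence
\begin{equation}\label{duh}
u(t)=i\int_{-\infty}^te^{i(t-s)\Delta}F(u(s))\,ds=-i\int_t^\infty e^{i(t-s)\Delta}F(u(s))\,ds
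\end{equation}
as weak limits in $\dot H^1$.

\subsection{Low frequencies}
The following bound is contained in \cite[Lemma~3.1]{SZ}. We include a short proof.

\begin{lemma}\label{L:L4}
We have $\|u(t)\|_5^5\lesssim\|u(t)\|_4^2\lesssim1$ for all $t\in\R$.
\end{lemma}

\begin{proof}
The first inequality is H\"older's. Let $\beta_N=\sup_t\|u_{\le N}\|_\infty\lesssim N^{1/2}$ and $\eps_N=\sup_tN\|u_N\|_2$. Then $\eps_N\to0$ as $N\to0$. We have $P_NF(u_{\le N/32})=0$ and
\[
\|F(u_{\le M})-F(u_{\le M/2})\|_1\lesssim\|u_M\|_2\,\|u\|_6^3\,\beta_M .
\]
Summing over $M>N/32$ and using \eqref{kernel} and \eqref{duh}, we get
\[
\beta_N\lesssim\sum_M\min\{1,\tfrac NM\}\eps_M\beta_M\le C_{N_0}N+\sum_{M\le N_0}\min\{1,\tfrac NM\}\eps_M\beta_M .
\]
For $N_0$ small, iteration starting from $\beta_M\lesssim M^{1/2}$ yields $\beta_N\lesssim N^{3/4}$. Then $\|u_N\|_5^5\lesssim\beta_N^3N^{-2}\lesssim\min\{N^{1/4},N^{-1/2}\}$, so $F(u)\in L_t^\infty L_x^1$. Now \eqref{duh} gives $\beta_N\lesssim N$, and \eqref{refined} finishes the proof.
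\end{proof}

Define
\[
Z(T)=\sup_{|I|=T}\int_I\|u\|_4^4\,dt,\qquad\alpha_N(t)=\sup_x\iint|\Phi_N(t-s,x-y)|\,|u(s,y)|^5\,dy\,ds,
\]
so that $Z(T)\lesssim T$ and $\alpha_N\lesssim N$. In the notation of Section~\ref{S:trunc}, we have $\|\nabla l\|_2\to0$ as $k\to0$, uniformly in $I$. By \eqref{duh},
\[
l(t)=i\int_{-\infty}^{t_0}e^{i(t-s)\Delta}P_{\le k}F(u(s))\,ds .
\]
Together with Bernstein's inequality and \eqref{refined}, this gives
\begin{equation}\label{lbounds}
\|l\|_\infty+k^{-1}\|\nabla l\|_\infty\lesssim\alpha_k,\qquad\|l\|_4^4\lesssim\sup_{N\le k}N^{-2}\alpha_N^2\lesssim1 .
\end{equation}
Since $|h|^5+|h||l|^4\lesssim|u|^5+|l|^5$, we deduce from \eqref{laws} and \eqref{errors} that
\begin{equation}\label{zeta}
\|\mathfrak m\|_1+\|\mathfrak p\|_1+k^{-1}\|\mathfrak f\|_1\lesssim\zeta:=\alpha_k(\|u\|_4^2+\alpha_k),\qquad\sup_I\|h\|_2^2\lesssim k^{-2}+\int_I\zeta\,dt .
\end{equation}
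We also have $\|\mathfrak m\|_1\lesssim\|\nabla l\|_2$.

\subsection{The weights}\label{S:weights}
Fix $1<p<\frac32$. From now on constants may depend on $p$. We write $\langle z\rangle=(1+|z|^2)^{1/2}$.

\begin{lemma}\label{L:weight}
There is a smooth radial function $a(z)=|z|^p+b(z)$ such that
\[
|\nabla^ma|\lesssim_m\langle z\rangle^{p-m},\qquad\nabla^2a\gtrsim\langle z\rangle^{p-2}\Id,\qquad-\Delta^2a\gtrsim\langle z\rangle^{p-4}.
\]
The function $b$ is bounded and Lipschitz, with $|\Delta b|\lesssim|z|^{p-4}$ for $|z|\ge1$. Its Fourier transform $\hat b\in L^1\cap L^\infty$ is continuous and nonnegative, vanishes near the origin, and is positive for large $|\xi|$.
\end{lemma}

\begin{proof}
The function $\langle z\rangle^p$ satisfies the three displayed bounds. Indeed, its Hessian is at least $p(p-1)\langle z\rangle^{p-2}$, and
\[
\frac{-\Delta^2\langle z\rangle^p}{p(2-p)}=(p^2-1)\langle z\rangle^{p-4}+2(4-p)(p-1)\langle z\rangle^{p-6}+(4-p)(6-p)\langle z\rangle^{p-8}.
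\]
The difference $b^\circ=\langle z\rangle^p-|z|^p=\frac p2\int_0^1(s+|z|^2)^{\frac p2-1}ds$ is an average of Gaussians. Its Fourier transform is therefore positive, radially decreasing and integrable. Put $b=b^\circ-P_{\le1/L}b^\circ$. Since
\[
|\nabla^mP_{\le1/L}b^\circ|\lesssim_m(L+|z|)^{p-2-m},
\]
all claims hold when $L$ is large.
\end{proof}

Set $a_R=R^pa(\cdot/R)$, $b_R=R^pb(\cdot/R)$ and $\omega_R(z)=(R+|z|)^{p-2}$. Choose $\gamma$ with $\gamma^{-1}\omega_R\Id\le\nabla^2a_R\le\gamma\,\omega_R\Id$. Applying H\"older's inequality, and then Sobolev embedding to $\omega_R^{1/2}|h|$, we find that for any set $B$ and any $y$,
\begin{equation}\label{wsob}
\int_{B^c}\omega_R(x-y)|h|^6dx\lesssim\|h\|_{L^6(B^c)}^4\int\Bigl[\omega_R(x-y)\bigl|\nabla|h|\bigr|^2+\frac{\rho}{(R+|x-y|)^{4-p}}\Bigr]dx .
\end{equation}

We now choose parameters. By Proposition~\ref{P:psd}, there are $L_0$ and $c_1>0$ such that every block $J=[t_*-\tau,t_*+\tau]$ satisfies
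\begin{equation}\label{blockpos}
\int_JA:\T(u)\,dt\ge c_1|J|,\qquad\int_J(\tau-|t-t_*|)\,A:\T(u)\,dt\ge c_1\tau^2
\end{equation}
whenever $\gamma^{-1}\Id\le A\le\gamma\,\Id$. For the second inequality, apply the proposition on $[t_*-r,t_*+r]$ and integrate in $r$.

Fix $\eps>0$, small in terms of $c_1$, $p$ and $\X$. Write $\lambda_*=\lambda(t_*)$ and $x_*=x(t_*)$, and let $B$ be the ball with center $x_*$ and radius $R_1\lambda_*$. By Lemmas~\ref{L:ap}(ii) and~\ref{L:gal}(i), we can choose $R_1$ so that for all small $k$ and all $t\in J$,
\begin{equation}\label{core}
\|\nabla h\|_{L^2(B^c)}+\|h\|_{L^6(B^c)}+\Bigl|\int_B\Theta(h)-\T(u)\Bigr|+\frac{|\int_Bj|^2}{\int_B\rho}\le\eps,\qquad\int_B\rho\gtrsim_{L_0}\lambda_*^2 .
\end{equation}
Finally, let $R_2\gg R_1/\eps$. If $R\ge R_2\lambda_*$, then
\begin{equation}\label{freeze}
|\nabla^2a_R(x-y)-\nabla^2a_R(x_*-y)|\le\eps\,\omega_R(x_*-y)\qquad\text{for }x\in B,\ y\in\R^3 .
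\end{equation}

\subsection{A one-particle estimate}

\begin{proposition}\label{P:gain}
For $N\le1$ and any interval $I$, we have $\int_I\alpha_N^2\,dt\lesssim N^{9/4}Z(|I|)$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{occ}
\int_I\int_{|x-y|\le r}|u|^6\,dx\,dt\lesssim r|I|^{\frac38}\qquad\text{for }y\in\R^3,\ r\ge1,\ |I|\ge1 .
\end{equation}
We may assume that $T=|I|$ is large. Take $p=1+\frac1{96}$, $R=R_2$, $k\sim T^{-1/3}$ and $D=T^4$. Since $\zeta\lesssim k$, \eqref{zeta} gives $\|h\|_2\lesssim T^{1/3}$ and $\int_I\|\mathfrak f\|_1dt\lesssim T^{1/3}$.

Let $\chi$ be a smooth radial cutoff to the unit ball. Pair the second equation in \eqref{laws} with $\nabla[\chi(\cdot/D)a_R](x-y)$, which is $O(D^{p-1})$. Removing the cutoff from the terms that contain $\Theta$ and $\rho$ costs $O(TD^{p-2})=O(1)$. With all weights evaluated at $x-y$, we obtain
\begin{equation}\label{mor1}
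\int_I\int\Bigl[2\nabla^2a_R:\Theta(h)-\tfrac12\Delta^2a_R\,\rho\Bigr]dx\,dt\lesssim D^{p-1}T^{\frac13}+\int_I\int\omega_R|\mathfrak p|\,dx\,dt .
\end{equation}

Partition $I$ into blocks and a remainder of length at most $L_0$. Consider one block $J$, and put $\varpi=\omega_R(x_*-y)$. By \eqref{blockpos}--\eqref{freeze}, the integral of $\nabla^2a_R:\Theta(h)$ over $J\times B$ is at least $(c_1-C\eps)\varpi|J|$. On $B^c$ the kinetic term is positive. The potential term on $B^c$ is absorbed by means of \eqref{wsob}, at the cost of a further $C\eps^4\varpi|J|$. Hence the left side of \eqref{mor1} is at least $c\iint\omega_R|h|^6-C$.

For any $\eps'>0$ we have $|\mathfrak p|\le\eps'|h|^6+C_{\eps'}|l|^6$. Moreover $\int_I\|l\|_6^6dt\lesssim k^2T\sim T^{1/3}$ by \eqref{lbounds}. We conclude that $\iint\omega_R|u|^6\lesssim D^{p-1}T^{1/3}=T^{3/8}$, which implies \eqref{occ}.

By \eqref{kernel}, \eqref{occ} and a dyadic decomposition in $|t-s|$ and $|x-y|$,
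\[
\iint|\Phi_N(t-s,x-y)|\,|u(s,y)|^6\,dy\,ds\lesssim\sum_{S\ge N^{-2}}S^{-\frac32}\cdot NS\cdot S^{\frac38}\lesssim N^{\frac54}.
\]
The Cauchy--Schwarz inequality now gives $\alpha_N^2\lesssim N^{5/4}\,\kappa_N*\|u\|_4^4$. Integrate this over $I$.
\end{proof}

\subsection{The interaction estimate}

\begin{proposition}\label{P:Z}
For $T\ge1$, we have $Z(T)\lesssim T^{1/4}$.
\end{proposition}

\begin{proof}
Take $p=1+\frac1{500}$ and choose the parameters of Section~\ref{S:weights} accordingly. We may assume that $Z=Z(T)$ is large, and hence so is $T$. Let $I$ be any interval of length $T$; after a time translation, $I=[-\frac T2,\frac T2]$. Choose $k\sim Z^{-8/25}$ and $D=T^4$. Proposition~\ref{P:gain}, \eqref{lbounds} and \eqref{zeta} yield
\begin{equation}\label{sizes}
\int_I\zeta\,dt\lesssim k^{\frac98}Z\sim k^{-2},\qquad\sup_I\|h\|_2\lesssim k^{-1},\qquad\int_I\|l\|_4^4\,dt\lesssim k^{\frac14}Z\lesssim k^{-3}.
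\end{equation}

\emph{Step 1: the identity.} For $0\le R\lesssim1$, let $\tilde a_R=\chi(\cdot/D)|\cdot|^p+b_R$, where $b_0=0$. Define
\[
\mathcal M_R(t)=4\iint\nabla\tilde a_R(x-y)\cdot j(x)\rho(y)\,dx\,dy=O(D^{p-1}k^{-3}).
\]
By \eqref{laws}, $\mathcal M_R'=\mathcal B_R+O(\mathfrak e)$, where
\[
\mathcal B_R=\iint\Bigl\{8\nabla^2a_R(x-y):\bigl[\rho(y)\Theta(h)(x)-j(x)\otimes j(y)\bigr]-2\Delta^2a_R(x-y)\rho(x)\rho(y)\Bigr\}\,dx\,dy
\]
and $\mathfrak e=D^{p-1}k^{-1}\zeta+D^{p-2}k^{-2}$. The second term in $\mathfrak e$ accounts for the cutoff. To estimate the term containing $\mathfrak p$, we used $|\Delta\tilde a_R(z)|\lesssim D^{p-1}|z|^{-1}$ and Hardy's inequality. By \eqref{sizes}, $\int_I\mathfrak e\,dt\lesssim D^{p-1}k^{-3}$.

\emph{Step 2: positivity on a block.} Let $J=[t_*-\tau,t_*+\tau]\subset I$ be a block, and let $R\ge R_2\lambda_*$. We claim that
\begin{equation}\label{Bpos}
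\int_J(\tau-|t-t_*|)\,\mathcal B_R\,dt\gtrsim\int_J(\tau-|t-t_*|)\,\mathcal D_R\,dt,\qquad\mathcal D_R:=\iint\frac{\rho(x)\rho(y)\,dx\,dy}{(R+|x-y|)^{4-p}} .
\end{equation}
Put
\[
A(t)=\int\nabla^2a_R(x_*-y)\rho(t,y)\,dy,\qquad\varpi(t)=\int\omega_R(x_*-y)\rho(t,y)\,dy .
\]
Then $\gamma^{-1}\Id\le A/\varpi\le\gamma\,\Id$, and $\varpi\gtrsim_{L_0}R^{p-2}\lambda_*^2$. By \eqref{laws},
\[
|A'|+|\varpi'|\lesssim R^{-1}(R^{p-2}\varpi)^{\frac12}+R^{p-2}\|\mathfrak m\|_1\lesssim_{L_0}\bigl(R_2^{-1}+\|\nabla l\|_2\bigr)\lambda_*^{-2}\varpi .
\]
So for $R_2$ large and $k$ small, $A$ and $\varpi$ vary by at most $\eps\varpi(t_*)$ on $J$.

Let $w=j/\rho$ on $\{\rho>0\}$. Almost everywhere,
\[
\Re(\nabla\bar h\otimes\nabla h)=\nabla|h|\otimes\nabla|h|+\rho\,w\otimes w .
\]
As in \cite{PV}, the terms of $\mathcal B_R$ that contain $w$ add up to
\[
4\iint\nabla^2a_R(x-y):\bigl(w(x)-w(y)\bigr)^{\otimes2}\rho(x)\rho(y)\,dx\,dy .
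\]
Discard the pairs with both points outside $B$, and use \eqref{freeze} on the others. Let $\bar w=\int_Bj/\int_B\rho$. For every $\xi\in\R^3$ we have $\int_B\rho(w-\xi)^{\otimes2}\ge\int_B\rho(w-\bar w)^{\otimes2}$ as matrices. The expression is therefore at least
\[
8(1-C\eps)\,A:\int_B\rho\,(w-\bar w)^{\otimes2}\ge8A:\int_B\rho\,w\otimes w-C\eps\varpi,
\]
where we used \eqref{core}.

Adding the remaining terms with $x\in B$ gives at least $8A(t_*):\T(u(t))-C\eps\varpi(t_*)$. For $x\notin B$, the term containing $\nabla|h|$ is positive. The potential term there is absorbed by \eqref{wsob}, integrated against $\rho(y)\,dy$. Therefore
\[
\mathcal B_R(t)\ge8A(t_*):\T(u(t))-C\eps\varpi(t_*)+c\,\mathcal D_R(t)\qquad\text{on }J,
\]
and \eqref{Bpos} follows from \eqref{blockpos}.

\emph{Step 3: the radius.} Let
\[
V_R=\iint b_R(x-y)\rho(x)\rho(y)\,dx\,dy=cR^{p+3}\int\hat b(R\xi)|\hat\rho(\xi)|^2\,d\xi .
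\]
We claim that there are $\kappa,R_3>0$ such that for small $k$ and each $t$, the function $R\mapsto V_R(t)-\kappa R^{p+4}$ attains its maximum at some $R\in[R_2\lambda(t),R_3\lambda(t)]$.

By scaling we may assume that $\lambda(t)=1$ and $u(t)\in\K$. The map $f\mapsto|f|^2$ is Lipschitz from bounded subsets of $\dot H^1$ to $\dot W^{1,3/2}\subset\dot H^{1/2}$. Also,
\begin{equation}\label{VR}
0\le R^{-p-4}V_R\lesssim\int\min\{R^{-1},|\xi|\}|\hat\rho|^2\,d\xi\lesssim1 .
\end{equation}
Thus the Fourier expression defines a continuous function $V_R[f]$ of $f\in\dot H^1$.

If $f\ne0$, then $\sup_RV_R[f]=\infty$. Otherwise $\rho_f=|f|^2$ would satisfy $\int_{|\xi|\le N}|\hat\rho_f|^2\lesssim N^{3+p}$ for all $N$, and hence $\|e^{\Delta/N^2}\rho_f\|_\infty\lesssim N^{3+p/2}$. But $\rho_f\ge0$ forces $e^{\Delta/N^2}\rho_f(0)\gtrsim N^3$ as $N\to0$.

By compactness of $\K$, we can thus make the maximum as large as we like by taking $\kappa$ small and then $k$ small. By \eqref{VR}, this forces $R\ge R_2$. On the other hand, the integral in \eqref{VR} is at most $o(1)+C\|\nabla l\|_2^2$ as $R\to\infty$, uniformly on $\K$. So $V_R<\kappa R^{p+4}$ for all $R$ beyond some $R_3$. The claim follows.

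\emph{Step 4: convexity.} Constants may now depend on $L_0$ and $R_3$. Define the continuous functions
\[
U(t)=\int_0^t\mathcal M_0\,ds+\max_{R>0}\bigl[V_R(t)-\kappa R^{p+4}\bigr],\qquad\mathcal D(t)=\mathcal D_{\lambda(t)}(t)\gtrsim\lambda(t)^p .
\]
Then $|U|\lesssim TD^{p-1}k^{-3}$ on $I$.

Let $|t_*|\le T/3$. By continuity of $\lambda$, there is a block $J=[t_*-\tau,t_*+\tau]\subset I$. Let $R\sim\lambda_*$ be a maximizer at time $t_*$. The function $\int_0^t\mathcal M_0+V_R-\kappa R^{p+4}$ lies below $U$ and agrees with $U$ at $t_*$. Its derivative is
\[
\mathcal M_R+2\int(b_R*\rho)\,\mathfrak m\,dx=\mathcal M_R+O\bigl(R^{p+2}\|\nabla l\|_2\bigr),
\]
because $\|b_R*\rho\|_\infty\lesssim R^{p+2}\|\rho\|_{\dot H^{1/2}}$. On $J$ we have $\mathcal D_R\sim\mathcal D\gtrsim R^p$, and $\tau\sim R^2$. For small $k$, \eqref{Bpos} therefore gives
\[
U(t_*+\tau)+U(t_*-\tau)-2U(t_*)\ge\int_J(\tau-|t-t_*|)(c\,\mathcal D-C\mathfrak e)\,dt .
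\]

Let $\Psi_1''=c\,\mathcal D$ and $\Psi_2''=C\mathfrak e$, with $\Psi_1(0)=\Psi_2(0)=\Psi_2'(0)=0$ and $\Psi_1(\frac T3)=\Psi_1(-\frac T3)$. The function $g=U-\Psi_1+\Psi_2$ satisfies $2g(t_*)\le g(t_*+\tau)+g(t_*-\tau)$. The rightmost point $t$ at which $g$ attains its maximum over $I$ must then have $|t|>T/3$. Since $\Psi_1$ is convex and $g(t)\ge g(0)$,
\[
\tfrac c2\int(\tfrac T3-|s|)_+\mathcal D(s)\,ds=\Psi_1(\tfrac T3)\le\Psi_1(t)\le U(t)-U(0)+\Psi_2(t)\lesssim TD^{p-1}k^{-3}.
\]
Hence $\int_{|t|\le T/6}\mathcal D\,dt\lesssim T^{4(p-1)}k^{-3}$.

\emph{Step 5: conclusion.} Compare $\rho$ with its mollification at the scale $r=\lambda(t)+T^{-1}$. This gives
\[
\|h\|_4^4\lesssim r^{-3}\iint_{|x-y|\le r}\rho(x)\rho(y)\,dx\,dy+r\|\rho\|_{\dot H^{1/2}}^2\lesssim r^{1-p}\mathcal D+r\lesssim T^{p-1}\mathcal D+T^{-1}.
\]
Combine this with \eqref{sizes}. As $I$ was arbitrary,
\[
Z(T)\le3Z(\tfrac T3)\lesssim T^{5(p-1)}k^{-3}\sim T^{\frac1{100}}Z(T)^{\frac{24}{25}} .
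\]
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:virial}]
Lemma~\ref{L:L4} and Proposition~\ref{P:Z} give $\int_I\|F(u)\|_1\,dt\lesssim|I|^{5/8}$ for $|I|\ge1$. Pair the two formulas in \eqref{duh}, as in \cite{CKSTT,KV}. For $N\le1$,
\[
\|u_N(t)\|_2^2\lesssim\iint_{s<t<s'}\kappa_N(s'-s)\|F(u(s))\|_1\|F(u(s'))\|_1\,ds\,ds'\lesssim\sum_{S\ge N^{-2}}S^{-\frac32+\frac54}\lesssim N^{\frac12}.
\]
So $u$ has finite mass, which is conserved, and $\|u_{\le N}(t)\|_2\lesssim N^{1/4}$ uniformly in $t$.

Since $\lambda(t)\lesssim\|u(t)\|_4^4$, Proposition~\ref{P:Z} also provides times $t_n$ with $\lambda(t_n)\to0$. By compactness, $\|u_{>N}(t_n)\|_2\to0$ for each $N$. The mass is therefore zero, a contradiction.
\end{proof}

\section{Modulation analysis}\label{S:modulation}

For a solution $u$, write $e=E(u)-E(W)$ and $\sigma(t)=\|u(t)\|_6^6-\|W\|_6^6$. Then
\begin{equation}\label{Ksigma}
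K(u)=2e-\tfrac23\sigma,\qquad K(u)\ge\|u\|_6^2\bigl(\|W\|_6^4-\|u\|_6^4\bigr),
\end{equation}
where the inequality comes from \eqref{sob}. This section proves the following.

\begin{proposition}\label{P:pos}
There is an absolute constant $\eta>0$ with the following property. Let $\X$ be a compact family of constant energy on which $\sigma\le\eta$.
\begin{itemize}
\item[(i)] If $e\le0$, then $\sigma<0$ on $\X\setminus\W$.
\item[(ii)] If $\X\cap\W=\emptyset$, then $\X$ has positive virial.
\end{itemize}
\end{proposition}

If $e\ge\eta$, then $K\ge\eta$ and there is nothing to prove. So we fix a solution $u$ in $\X$ and a number $\delta>0$ with $e\le\delta^2\le\eta$. Implicit constants in this section are absolute, and $\|\cdot\|$ denotes the $\dot H^1$ norm.

\subsection{The linearized flow}
Let $L_+=-\Delta-5W^4$, $L_-=-\Delta-W^4$ and $\Lambda=\frac12+x\cdot\nabla$. For $v=v_1+iv_2$, put
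\[
\mathcal Lv=L_-v_2-iL_+v_1,\qquad\mathcal Q(v)=\langle L_+v_1,v_1\rangle+\langle L_-v_2,v_2\rangle .
\]
The operator $\mathcal L$ is a bounded perturbation of $i\Delta$ on $\dot H^1$, and its flow conserves $\mathcal Q$. We use the following facts from \cite[Appendix~D]{Rey} and \cite{DM}.
\begin{itemize}
\item The null space of $\mathcal L$ and of $\mathcal Q$ is $\mathcal N=\operatorname{span}_\R\{iW,\Lambda W,\partial_1W,\partial_2W,\partial_3W\}$.
\item $\mathcal Q(W)<0$, while $\mathcal Q(v)\gtrsim\|v\|^2$ if $v$ is orthogonal in $\dot H^1$ to $W$ and $\mathcal N$.
\item There are Schwartz functions $Y_\pm$ with $\mathcal LY_\pm=\pm e_0Y_\pm$, where $e_0>0$.
\end{itemize}

Fix a complement $X$ of $\mathcal N$ in $\dot H^1$, defined by orthogonality in $L^2$ to five functions in $C_c^\infty$. We identify $X$ with $\dot H^1/\mathcal N$. On this space $\mathcal Q$ is nondegenerate of index one, and $\mathcal Q(Y_\pm)=0$. After normalizing $Y_\pm$, we can write any $v\in X$ as
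\[
v=\alpha Y_++\beta Y_-+v_c,\qquad\mathcal Q(v)=-\alpha\beta+\mathcal Q(v_c),\qquad\mathcal Q(v_c)\sim\|v_c\|^2 .
\]
Here $v_c$ lies in the $\mathcal Q$-orthogonal complement $X_c$ of $Y_\pm$. The coordinates $\alpha,\beta$ are $L^2$ pairings with Schwartz functions, and they vanish on $\mathcal N$.

The flow $e^{s\mathcal L}$ acts on $(X_c,\mathcal Q)$ by isometries. By Lemma~\ref{L:spec}, its generator has no eigenvalues. Multiplication by $W^2$ is compact from $\dot H^1$ to $L^2$. So the RAGE theorem \cite[Theorem~XI.115]{RS} gives
\begin{equation}\label{rage}
\lim_{L\to\infty}\ \sup_{f\in X_c,\ \|f\|\le1}\ \frac1L\int_0^L\|W^2e^{s\mathcal L}f\|_2\,ds=0 .
\end{equation}

\subsection{Modulation and ejection}
Fix a small $\sigma_0>0$, and let $\eta\ll\sigma_0$. At times when $|\sigma|<\sigma_0$, the function $u(t)$ almost optimizes \eqref{sob}, so it is close to $\W$ \cite{Li}. The implicit function theorem gives $C^1$ parameters such that
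\[
u(t,x)=e^{i\theta}\lambda^{-\frac12}(W+v)\bigl(\tfrac{x-x(t)}{\lambda}\bigr),\qquad v(t)\in X\ \text{small}.
\]
This $\lambda$ is comparable to the scale defined earlier, so we keep the same letter. With $ds=\lambda^{-2}dt$,
\begin{equation}\label{veq}
v_s=\mathcal Lv+O(W^3|v|^2+|v|^5)+\bigl(-i\theta_s+\tfrac{\lambda_s}\lambda\Lambda+\tfrac{x_s}\lambda\cdot\nabla\bigr)(W+v).
\end{equation}
Testing against the functions that define $X$ gives
\begin{equation}\label{modeq}
|\theta_s|+|\tfrac{\lambda_s}\lambda|+|\tfrac{x_s}\lambda|\lesssim n+\|v\|^2,\qquad n:=\|W^2v\|_2\lesssim\|v\| .
\end{equation}
Likewise $\alpha_s=e_0\alpha+O(\|v\|^2)$ and $\beta_s=-e_0\beta+O(\|v\|^2)$. In terms of $y=\alpha+\beta$ and $z=\alpha-\beta$,
\begin{equation}\label{ode}
y_s=e_0z+O(\|v\|^2),\qquad z_s=e_0y+O(\|v\|^2).
\end{equation}

Expanding the energy and the $L^6$ norm, we find
\begin{equation}\label{expand}
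2e=\mathcal Q(v)+O(\|v\|^3),\qquad\sigma=6\langle W^5,v_1\rangle+O(n^2+\|v\|^3).
\end{equation}
Since $4\alpha\beta=y^2-z^2$, we get $\|v\|\lesssim|y|+\delta$. Coercivity of $\mathcal Q$ gives $\|v\|\lesssim|\sigma|+\delta$. Hence there is an absolute constant $M$ such that
\begin{equation}\label{comparable}
|y|\ge M\delta\quad\Longrightarrow\quad|\sigma|\sim|y|\sim\|v\| .
\end{equation}

Fix $y_0\ll\sigma_0$, and assume $M\sqrt\eta\ll y_0$. Set $d(t)=\min\{|y|,y_0\}$ when $|\sigma|<\sigma_0$, and $d(t)=y_0$ otherwise. This function is continuous. An \emph{excursion} is a component of $\{d>M\delta\}$ on which $d$ attains the value $y_0$. Times that lie in no excursion are called \emph{quiet}.

\begin{lemma}[Ejection]\label{L:eject}
At quiet times, $d\le2M\delta$ and $\|v\|\lesssim\delta$. On an excursion, $-\sigma\gtrsim d$. If an excursion has a finite left endpoint $t_0$, then the integral of $K(u)$ over it is $\gtrsim\lambda(t_0)^2$.
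\end{lemma}

\begin{proof}
Let $J$ be a component of $\{M\delta<d<y_0\}$, and let $m=\sup_J|y|$. On $J$ the function $y$ has a fixed sign, and $z_s=e_0y\,(1+O(y_0))$. Thus $\int_J|y|\,ds\lesssim m$. So $J$ has finite length in $s$. By \eqref{modeq}, $\lambda$ varies by a bounded factor on $J$, and hence $J$ is bounded.

By \eqref{ode}, $|y|$ differs on $J$ from a convex function of $s$ by $O(m^2)$. If $d=M\delta$ at both endpoints of $J$, this gives $m\le2M\delta$. The first claim follows.

On an excursion, $|\sigma|\gtrsim d$ by \eqref{comparable}, so $\sigma$ has a fixed sign. Where $d=y_0$ we have $|\sigma|>\eta$, so the sign is negative.

Finally, consider the component $J$ that begins at $t_0$. There $\lambda\sim\lambda(t_0)$ and $|y_s|\lesssim y_0$. So $|y|\ge y_0/2$ on an $s$-interval of length $\gtrsim1$. By \eqref{Ksigma}, $K\gtrsim1$ on this interval, and $K>0$ on the whole excursion.
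\end{proof}

\subsection{Quiet intervals}
The next lemma is where the slow decay of $W$ helps us.

\begin{lemma}[Slow motion of the phase and scale]\label{L:holder}
If $[s_1,s_2]$ is quiet and $s_2-s_1\le\delta^{-2}$, then
\[
|\theta(s_2)-\theta(s_1)|+\bigl|\log\tfrac{\lambda(s_2)}{\lambda(s_1)}\bigr|\lesssim\delta(s_2-s_1)^{\frac14}.
\]
\end{lemma}

\begin{proof}
By \eqref{modeq}, we may assume that $R:=(s_2-s_1)^{1/2}\ge1$. Normalize $\lambda(s_1)=1$. By a continuity argument, we may also assume that $\frac12\le\lambda\le2$ on the interval. Fix a nonzero radial $0\le\psi\in C_c^\infty(\{10<|x|<20\})$, and set
\[
q(t)=R^{-2}\int u(t,x)\,\psi\bigl(\tfrac{x-x(t)}R\bigr)\,dx .
\]
By H\"older's inequality,
\[
q=e^{i\theta}g(\lambda)+O(\delta R^{\frac12}),\qquad g(\lambda)=\lambda^{\frac12}\int\bigl(\tfrac{\lambda^2}{R^2}+\tfrac{|x|^2}3\bigr)^{-\frac12}\psi(x)\,dx .
\]
Here $g\sim1$ and $g'\sim1$, uniformly in $R\ge1$.

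Now differentiate $q$. The ground state contributes nothing, because $\Delta W+W^5=0$ and $\psi$ is radial. The other terms in $\Delta u+F(u)$ contribute $O(\delta R^{-3/2})$. Since $|x'(t)|\lesssim\delta$, the motion of the center contributes $O(\delta^2R^{-1/2})$. As $R\le\delta^{-1}$, we obtain $|q'|\lesssim\delta R^{-3/2}$. So $e^{i\theta}g(\lambda)$ stays within $O(\delta R^{1/2})\ll1$ of its initial value.
\end{proof}

\begin{lemma}[Local decay]\label{L:decay}
Let $\eps>0$. If $\delta$ is sufficiently small in terms of $\eps$, then $\int n\,ds\le\delta(\eps S+C_\eps)$ on every quiet interval of length $S$ in $s$.
\end{lemma}

\begin{proof}
Integrate the equation for $\alpha$ backward and the equation for $\beta$ forward. This gives $\int(|\alpha|+|\beta|)\,ds\lesssim\delta+\delta^2S$.

For $v_c$, fix a large $L$. Consider quiet intervals $[0,L]$ for a sequence of solutions with $\delta\to0$. By \eqref{veq} and \eqref{modeq}, a subsequence of $v/\delta$ converges weakly for each $s$. The limit $f$ is bounded in $\dot H^1$ by an absolute constant, and $f_s-\mathcal Lf\in L^\infty([0,L];\mathcal N)$. By uniqueness for the linear equation, $f_c(s)=e^{s\mathcal L}f_c(0)$ in $X_c$. Moreover, $W^2v_c/\delta\to W^2f_c$ in $L^2$ for each $s$.

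By \eqref{rage}, we can thus choose $L$ so that $\int\|W^2v_c\|_2\,ds\le\frac\eps2\delta L$ on all quiet intervals of length $L$, once $\delta$ is small. Subdividing the given interval completes the proof.
\end{proof}

\begin{lemma}\label{L:quiet}
Suppose that $e=\delta^2$ and that $\eta$ is small. If $Q$ is a quiet time interval of length $S\le\delta^{-2}$ in $s$, then
\[
\int_QK(u)\,dt\ge\delta^2|Q|-C\delta^{\frac12}\sup_Q\lambda^2 .
\]
\end{lemma}

\begin{proof}
Normalize $\lambda=1$ at the left endpoint of $Q$. By Lemma~\ref{L:holder}, $\lambda\sim1$ on $Q$ and $|Q|\sim S$.

Since $\Lambda W=W^3-\frac12W$, we have $L_+W^3=-2W^5$. The functions $W^3$, $\Lambda W^3$ and $\nabla W^3$ lie in $L^{6/5}$. Pairing the imaginary part of \eqref{veq} with $W^3$ therefore gives
\[
\tfrac d{ds}\langle W^3,v_2\rangle=2\langle W^5,v_1\rangle-\|W\|_4^4\,\theta_s+O(\delta n+\delta^3).
\]
By \eqref{Ksigma} and \eqref{expand},
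\[
K(u)=2\delta^2-2\tfrac d{ds}\langle W^3,v_2\rangle-2\|W\|_4^4\,\theta_s+O(\delta n+\delta^3).
\]
Integrating against $dt=\lambda^2ds$ and using \eqref{modeq}, we obtain
\begin{equation}\label{Kint}
\int_QK(u)\,dt=2\delta^2|Q|-2\|W\|_4^4\int\lambda^2\theta_s\,ds+O\Bigl(\delta+\delta\int(n+\delta^2)\,ds\Bigr).
\end{equation}

We estimate the middle term by Young's dyadic argument \cite{Yo}. Let
\[
\mathcal A(s_1,s_2)=\int_{s_1}^{s_2}\bigl(\lambda(s)^2-\lambda(s_1)^2\bigr)\theta_s\,ds .
\]
For $s_1<s_2<s_3$, Lemma~\ref{L:holder} gives
\begin{align*}
\mathcal A(s_1,s_3)-\mathcal A(s_1,s_2)-\mathcal A(s_2,s_3)&=\bigl(\lambda(s_2)^2-\lambda(s_1)^2\bigr)\bigl(\theta(s_3)-\theta(s_2)\bigr)\\
&=O\bigl(\delta^2(s_3-s_1)^{\frac12}\bigr).
\end{align*}
Bisect the interval repeatedly until the pieces have length at most $L$. The errors form a geometric series with sum $O(\delta^2SL^{-1/2})$. On each final piece, $|\mathcal A|\lesssim\delta L^{1/4}\int(n+\delta^2)\,ds$. The total increment of $\theta$ is $O(\delta^{1/2})$. Hence, by Lemma~\ref{L:decay},
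\[
\Bigl|\int\lambda^2\theta_s\,ds\Bigr|\lesssim\delta^{\frac12}+\delta^2SL^{-\frac12}+\delta^2L^{\frac14}(\eps S+\delta S+C_\eps).
\]
The same bound controls the last term in \eqref{Kint}. Now choose $L$ large, then $\eps$ small, and finally $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pos}]
Suppose first that $e\le0$, so that $\delta$ may be taken arbitrarily small. If $u(t)\notin\W$, then by Lemma~\ref{L:eject} the time $t$ is not quiet when $\delta$ is small. Hence $\sigma(t)<0$, which proves (i). If also $\X\cap\W=\emptyset$, then $K>0$ on $\X$ by \eqref{Ksigma}. By compactness $K$ has a positive lower bound, and \eqref{H} holds.

Now let $e=\delta^2>0$. On excursions $-\sigma\gtrsim\delta$, so there $K\ge c$ for some $c>0$ depending on $\X$. A compact interval $I$ meets only finitely many excursions. Their complement in $I$ is a finite union of quiet intervals $Q$.

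If $Q$ has length at least $\frac12\delta^{-2}$ in $s$, split it into pieces of length between $\frac12\delta^{-2}$ and $\delta^{-2}$. On each piece the first term in Lemma~\ref{L:quiet} dominates. Thus $\int_QK\,dt\ge\frac12\delta^2|Q|$.

If $Q$ is shorter, Lemma~\ref{L:quiet} loses $C\delta^{1/2}\sup_Q\lambda^2$. By Lemmas~\ref{L:eject} and~\ref{L:holder}, this is less than half the integral of $K$ over the excursion that follows $Q$. That excursion lies in $I$ unless $Q$ is the last quiet interval. Summing these estimates gives \eqref{H}.
\end{proof}

\section{Proof of the main results}\label{S:main}

We take $\eta<\|W\|_6^6$ as in Proposition~\ref{P:pos}.

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
Let $\X$ be the hull of $u$, and suppose that $\X\cap\W=\emptyset$. Lemma~\ref{L:gal}(ii) provides a compact family at rest of constant energy. It satisfies $\sigma\le\eta$, since boosts preserve the $L^6$ norm. It is disjoint from $\W$, because it lies either in $\X$ or in $L^2$. By Proposition~\ref{P:pos}(ii) it has positive virial, which contradicts Theorem~\ref{T:virial}.

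Therefore $W\in\X$, and so $E(u)=E(W)$. Suppose that $u(0)\notin\W$. Then $\sigma(0)<0$ by Proposition~\ref{P:pos}(i), and hence $\|\nabla u(0)\|_2<\|\nabla W\|_2$. By Theorem~\ref{T:known}, $u$ scatters in some time direction, and $\|u(t)\|_6\to0$ in that direction. This is impossible for a nonzero almost periodic solution.
\end{proof}

For Theorem~\ref{T:bubble} we need an almost periodic weak limit of $u$. A general result of this type is proved in \cite{DKM2}. Under \eqref{hyp}, a variant of the argument of \cite{KM} suffices.

\begin{proof}[Proof of Theorem~\ref{T:bubble}]
Assume that $S_{[0,T_+)}(u)=\infty$. Fix $T_m\uparrow T_+$ such that $\sigma\le\eta$ on $[T_1,T_+)$. By \eqref{sob},
\begin{equation}\label{coercive}
\|f\|_6^6\le2\|W\|_6^6\quad\Longrightarrow\quad E(f)\sim\|\nabla f\|_2^2 .
\end{equation}
In particular, $u$ is bounded in $\dot H^1$.

Call a solution on a compact interval \emph{$m$-admissible} if it is a limit, weakly in $\dot H^1$ at each time, of pieces of $u|_{[T_m,T_+)}$ transformed by $G$ and by time translation. Call it \emph{admissible} if this holds for all $m$. Bounded families of solutions are equicontinuous in the weak topology, so such limits are uniform in time. Hence these classes are preserved by symmetries, restrictions and weak limits. Their members satisfy $\sigma\le\eta$.

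Call a sequence $(U_n,I_n)$ \emph{bad} if $U_n$ is $m_n$-admissible on $I_n$, with $m_n\to\infty$ and $S_{I_n}(U_n)\to\infty$. Suitable pieces of $u$ form a bad sequence. Let $E_c$ be the infimum of $\limsup E(U_n)$ over all bad sequences. It is attained, by a diagonal argument, and it is positive by the small-data theory. For each $E<E_c$, admissible solutions with energy at most $E$ have scattering size at most some $C(E)<\infty$.

\emph{Claim.} Let $(U_n,I_n)$ be bad, with $E(U_n)\to E_c$ and $0\in I_n$. Suppose that the scattering size of $U_n$ tends to infinity on each side of $0$. Then a subsequence of $U_n(0)$ converges in $\dot H^1$ modulo $G$.

To see this, apply Lemma~\ref{L:profile}. By decoupling, \eqref{coercive} applies to the profiles and the remainders. Suppose that $E(U^j)<E_c$ for every $j$. Given $M>0$, choose $J_n=[0,\tau_n]\subset I_n$ with $S_{J_n}(U_n)=M$. Along a subsequence, the endpoints of each rescaled interval $J_n^j$ converge to some $a_j\le b_j$ in $[-\infty,\infty]$.

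If $a_j=b_j$, then $S_{J_n^j}(U^j)\to0$. Otherwise $a_j\in\{0,-\infty\}$. The solutions $U_n$, viewed in the frame of the $j$th profile, have bounded Strichartz norms. So a subsequence converges weakly on $(a_j,b_j)$ to a solution of finite scattering size. By Duhamel's formula, this solution has data $\phi^j$ at $0$ if $a_j=0$, and scatters backward to $\phi^j$ if $a_j=-\infty$. It is therefore $U^j$. Hence $U^j$ is admissible on compact subintervals of $(a_j,b_j)$, and
\[
\limsup_nS_{J_n^j}(U^j)\le C(E(U^j)).
\]
For all but finitely many $j$, the small-data theory gives the summable bound $C\|\nabla\phi^j\|_2^{10}$. Lemma~\ref{L:profile} now bounds $M$ by a constant independent of $M$, which is absurd.

So one profile has energy $E_c$. The other profiles vanish, and the remainder tends to zero in $\dot H^1$. If the time shifts of this profile were unbounded, the scattering size of $U_n$ would be bounded on one side of $0$. This proves the claim.

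Apply the claim to a minimizing bad sequence, suitably translated in time. Let $U$ be the maximal-lifespan solution with the limiting data. By stability, $U$ is admissible on every compact subinterval of its lifespan, and it has infinite scattering size in both directions. Applying the claim to time translates of $U$ shows that $U$ is almost periodic. By Theorem~\ref{T:rigid}, $U\in\W$.

Thus $W$ is $n$-admissible on $[-n,n]$ for every $n$. A diagonal argument gives parameters for which the stated convergence holds and $[t_n-n\lambda_n^2,t_n+n\lambda_n^2]\subset[T_n,T_+)$.
\end{proof}

\appendix

\section{Absence of imaginary eigenvalues}\label{S:app}

Embedded eigenvalues of linearized Schr\"odinger operators have recently been excluded in several settings; see \cite{CGP,LY,Kim1}. We include a direct proof of the statement that we need. The positivity argument for $\ell\ge1$ follows the idea of \cite{CGP,LY}.

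\begin{lemma}\label{L:spec}
The operator $\mathcal L$ has no eigenvalues in $i\R$ on the complexification of $\dot H^1/\mathcal N$.
\end{lemma}

\begin{proof}
We have $W\sim\sqrt3|x|^{-1}$ and $\Lambda W\sim-\frac{\sqrt3}2|x|^{-1}$ at infinity. So the Fourier transform of a nonzero element of $\mathcal N$ behaves like $c|\xi|^{-2}$ or $(c\cdot\xi)|\xi|^{-2}$ near the origin, with $c\ne0$. Hence $\mathcal N\cap\dot H^{-1}=\{0\}$. If $\mathcal Lv\in\mathcal N$, it follows that $\mathcal Lv=0$ and $v\in\mathcal N$. Thus zero is not an eigenvalue.

An eigenvector with a nonzero imaginary eigenvalue lifts to $\dot H^1$. It yields $\omega>0$ and real $f,g\in\dot H^1$, not both zero, with
\[
L_+f=\omega g,\qquad L_-g=\omega f .
\]
These equations show that $f,g\in\dot H^1\cap\dot H^{-1}\subset L^2$, and then that $f$ and $g$ are smooth. We may assume that they are radial functions times a single spherical harmonic of degree $\ell$.

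Write the radial factors as $\tilde f/r$ and $\tilde g/r$. The system for $(\tilde f,\tilde g)$ is an integrable perturbation at infinity of one with characteristic roots $\pm\sqrt\omega$ and $\pm i\sqrt\omega$. By Levinson's theorem, square integrability implies that, after normalization,
\[
(\tilde f,\tilde g)=e^{-\sqrt\omega r}\bigl((1,-1)+o(1)\bigr),
\]
and the derivatives also decay exponentially.

\emph{The case $\ell\ge1$.} Let $r_0\ge0$ be the largest zero of $\tilde f\tilde g$. If $\tilde f(r_0)=0$, then $f_0=f\,1_{|x|>r_0}$ lies in $\dot H^1$ and
\[
\langle L_+f_0,f_0\rangle=\omega\int_{|x|>r_0}fg<0 .
\]
This is impossible, since $f_0$ is orthogonal to $W$. If $\tilde g(r_0)=0$, the same argument contradicts $L_-\ge0$.

\emph{The case $\ell=0$.} From $\Delta\Lambda=(\Lambda+2)\Delta$ we get
\[
L_+\Lambda g-(\Lambda+2)L_-g=-4W^5\,x\cdot\nabla(g/W).
\]
Since $\Lambda^*=-\Lambda-2$, it follows that
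\[
\omega\bigl(\|f\|_2^2+\|g\|_2^2\bigr)=-\langle L_-g,\Lambda f\rangle-\langle L_+f,\Lambda g\rangle=4\int W^5f\,x\cdot\nabla(g/W)\,dx .
\]
Let $J=r^2W^2(g/W)'$, so that $\omega f=-J'/(r^2W)$ and $J=O(r^3)$ at the origin. The last expression equals
\[
-\frac{16\pi}\omega\int_0^\infty\frac{W^2}rJJ'\,dr=\frac{8\pi}\omega\int_0^\infty\Bigl(\frac{W^2}r\Bigr)'J^2\,dr\le0 .
\]
Hence $f=g=0$, a contradiction.
\end{proof}

\end{document}
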